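\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\RR{\mathbb R}\def\TT{\mathbb T}\def\ZZ{\mathbb Z}\def\PP{\mathbb P}
\def\VV{\mathcal V}\def\KK{\mathcal K}\def\WW{\mathcal W}\def\FF{\mathcal F}
\def\eps{\varepsilon}\def\les{\lesssim}\def\ub{\bar u}
\def\div{\operatorname{div}}\def\curl{\operatorname{curl}}
\title[Failure of the 3D inviscid limit in generic domains]{Failure of the 3D inviscid limit and the exact rate of anomalous dissipation in generic $W^{2,p}$ domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the inviscid limit of the 3D Navier-Stokes equations with the no-slip condition in Kato's formulation, in which the data converge in $L^2$ and the forces tend to zero in $L^1_tL^2_x$. The Euler flow is assumed irrotational near the boundary. In a generic bounded domain of class $W^{2,p}$, with any $6<p<\infty$, we prove that the limit fails for every such flow which slips along the wall. The largest energy that can be dissipated in the limit by time $T$ is $\frac T3\int_{\partial\Omega}|u_0|^3+o(T)$. The same expression is an upper bound in every domain of this class.
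\end{abstract}
\maketitle

\section{Introduction}
Let $\Omega\subset\RR^3$ be a bounded domain. We compare solutions of the Navier-Stokes system
\begin{equation}\label{NS}
\partial_tu^\nu-\nu\Delta u^\nu+u^\nu\cdot\nabla u^\nu+\nabla p^\nu=f^\nu,\qquad \div u^\nu=0,\qquad u^\nu|_{\partial\Omega}=0
\end{equation}
with a solution $\ub$ of the unforced Euler equations which is tangent to $\partial\Omega$ and has initial datum $u_0$. Following Kato~\cite{Kato}, we call a family of Leray-Hopf solutions of \eqref{NS} on $[0,T]$ \emph{admissible} if
\begin{equation}\label{adm}
\|u^\nu(0)-u_0\|_{L^2}+\int_0^T\|f^\nu\|_{L^2}\,dt\to0\qquad\text{as }\nu\to0.
\end{equation}
The inviscid limit \emph{holds} if every admissible family converges to $\ub$ in $L^\infty(0,T;L^2)$. For smooth flows without boundary this follows from an energy estimate. In a smooth domain, Kato proved that a family converges exactly when its dissipation in a layer of width $\nu$ tends to zero. Whether this always happens is open.

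For unforced flows with well-prepared data, convergence on a short time interval is known under analyticity assumptions. Sammartino and Caflisch~\cite{SC} treated analytic data, and Maekawa~\cite{Mae} treated vorticity supported away from the wall. Data analytic only near the wall were handled by Kukavica, Vicol, and Wang~\cite{KVW} in 2D and by Wang~\cite{Wang} in 3D; see~\cite{BNNT} for curved planar domains. The instabilities of~\cite{Gre,GN} invalidate the Prandtl expansion, but they carry vanishing energy.

Vasseur and Yang~\cite{VY1,VY2} estimated how badly the limit could fail. In a smooth domain, the limiting values of $\|u^\nu(T)-\ub(T)\|_{L^2}^2$ and of the dissipation are $O(A^3T)$, where $A$ is the slip velocity. Weak Euler solutions built by convex integration separate at this rate~\cite{Sze,VY1}, but they are not known to be limits of Navier-Stokes flows. On the torus, Armegioiu~\cite{Arm} recently characterized the stationary Euler flows that are unique among admissible weak solutions, and computed the maximal energy loss of such solutions at a flat vortex sheet.

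The goal of this paper is to settle Kato's problem in generic domains whose curvature lies in $L^p$, with $p$ as large as we like, for Euler flows that are irrotational near the wall. The limit fails whenever the flow slips. The rate $A^3T$ is attained by smooth Navier-Stokes solutions in one fixed domain, and we find the exact constant for the dissipation. We do not settle the problem for smooth domains, and our solutions use the vanishing forces allowed by \eqref{adm}.

There are two difficulties. The first is to pass tangential momentum to the wall. We do this through the pressure. By duality, a Reynolds stress of finite energy can exert an arbitrary drag once every tangent field with bounded strain vanishes on the boundary, and generic domains have this property. The second difficulty is to produce the stress with smooth flows. Oscillations which carry a stress of order one ordinarily need a force of order one. We remove this force by rebuilding the oscillations repeatedly on their own fast time scale.

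Several ideas come from earlier work. Shnirelman~\cite{Shn} showed that planar parallel flows with equal energy and momentum can be joined by an arbitrarily small force. We prove the three-dimensional version that we need, by means of the Orr mechanism. The duality between stresses and fields of bounded strain, and the weighted test function in our upper bound, follow~\cite{Bre,Arm}. Our constant $1/3$ corresponds, under odd reflection across the wall, to the constant $1/12$ found in~\cite{Arm} for a flat vortex sheet.

\section{Preliminaries}
\subsection{Notation}
Throughout, $\Omega$ is bounded, connected, and of class $C^{1,\alpha}$ with $2/3<\alpha<1$. We write $\|\cdot\|$ for $L^2$ norms. The space of divergence-free fields in $C_c^\infty(\Omega)$ is $\VV$, its $L^2$ closure is $H$, and $\PP$ is the Leray projection. The strain of $\phi$ is $D\phi=\frac12(\nabla\phi+\nabla\phi^T)$. The torus $\TT=\RR/2\pi\ZZ$ carries the normalized measure, and $\langle\cdot\rangle$ is the average in $\theta\in\TT$.

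By Whitney's extension theorem we may fix a regularized distance $d\in C^{1,\alpha}(\overline\Omega)\cap C^\infty(\Omega)$. It is comparable to the distance to $\partial\Omega$, has $|\nabla d|=1$ on $\partial\Omega$, and obeys $|\nabla^2d|\les d^{\alpha-1}$. If $a>0$ is smooth on $\RR^3$, $g\in C(\overline\Omega)$, and $F\in C_c([0,\infty))$, then
\begin{equation}\label{layer}
\frac1t\int_\Omega F\Big(\frac d{at}\Big)g\,dx\to\int_0^\infty F\,ds\int_{\partial\Omega}ag\qquad\text{as }t\to0 .
\end{equation}

A \emph{path} is a divergence-free field $u(t)$, smooth in space and piecewise smooth in time, with finitely many jumps. Its \emph{cost} is
\[
\int\|\PP(\partial_tu+u\cdot\nabla u)\|\,dt+\sum_t\|u(t+)-u(t-)\| .
\]
The norm $\|u(t)\|$ changes by at most the cost. By interpolating linearly across the jumps in a very short time and mollifying, we can make a path smooth with an arbitrarily small increase in cost.

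\subsection{The Euler flow}
We assume that $\ub\in C^1([0,T_0];C^\alpha(\overline\Omega)\cap H)$ is smooth in the interior, that $\bar\omega=\curl\ub$ is supported in a fixed compact subset of $\Omega$, and that
\[
\partial_t\ub+\PP(\bar\omega\times\ub)=0,\qquad \ub(0)=u_0 .
\]
This is the analogue of the class in~\cite{Mae}. It contains, for instance, the steady potential flows in domains that are not simply connected. Since $\ub$ is tangent to the boundary and harmonic near it,
\begin{equation}\label{ubar}
|\nabla\ub|\les d^{\alpha-1},\qquad|\ub\cdot\nabla d|\les d^\alpha,\qquad\|\ub(t)\|=\|u_0\| .
\end{equation}

\subsection{Known results}
We use the following three facts.
\begin{itemize}
\item[(K)] \emph{The Korn and Morrey inequalities.} In a bounded Lipschitz domain, a field with $|D\phi|\le M$ differs from a rigid motion $c+\varpi\times x$ by $O(M)$ in $C^\gamma$, for every $\gamma<1$. The constant depends only on $\gamma$ and on the Lipschitz character of the domain.
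\item[(S)] \emph{Stokes estimates}~\cite{GM,GSS}. If $\int_\Omega k=0$, the Stokes system defines a linear map $k\mapsto b$ with $\div b=k$ and $b|_{\partial\Omega}=0$. It satisfies $\|b\|_{W^{1,q}}\les\|k\|_{L^q}$ for $1<q<\infty$, and $\|b\|_{C^{1,\beta}}\les\|k\|_{C^\beta}$ for $0<\beta<\alpha$.
\item[(R)] \emph{Rearrangements}~\cite{BG}. Every measure-preserving map of a rectangle is an $L^2$ limit of time-one flows of smooth, compactly supported, time-dependent divergence-free fields.
\end{itemize}

\section{Main Results}
\subsection{Pinned domains}
Let
\[
\KK=\{\phi\in H: D\phi\le I\text{ in the sense of distributions}\}.
\]
Since $D\phi$ is trace-free, $-2I\le D\phi\le I$ for $\phi\in\KK$. By (K), such a $\phi$ is continuous on $\overline\Omega$ and tangent to the boundary. We call $\Omega$ \emph{pinned} if every $\phi\in\KK$ vanishes on $\partial\Omega$. Smooth domains are not pinned. In a pinned domain,
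\begin{equation}\label{pin}
|\phi|\les d\qquad\text{uniformly for }\phi\in\KK .
\end{equation}
Indeed, the extension of $\phi$ by zero has strain at most $2$, so $|\phi(x)\cdot(x-y)|\le2|x-y|^2$ for $y\notin\Omega$. It remains to let $y$ range over an exterior ball whose radius and distance to $x$ are comparable to $d(x)$.

Fix a smooth bounded domain $\Omega_0$ and $6<p<\infty$. For $h$ in a small open ball $\mathcal B$ about $0$ in $W^{2,p}(\partial\Omega_0)$, let $\Omega_h$ be the domain bounded by the normal graph of $h$. It is of class $C^{1,\alpha}$ with $\alpha=1-2/p$.

\subsection{Main results}
Define the maximal anomalous dissipation by
\[
\mathcal M(T)=\sup\ \limsup_{\nu\to0}\ \nu\int_0^T\|\nabla u^\nu\|^2\,dt,
\]
where the supremum is over all admissible families.

\begin{theorem}\label{T1}
The set of $h\in\mathcal B$ for which $\Omega_h$ is pinned contains a dense $G_\delta$.
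\end{theorem}

\begin{theorem}\label{T2}
For all $\Omega$ and $\ub$ as in Section~2,
\[
\mathcal M(T)\le\frac T3\int_{\partial\Omega}|u_0|^3+o(T)\qquad\text{as }T\to0 .
\]
If $\Omega$ is pinned, then equality holds.
\end{theorem}

\begin{theorem}\label{T3}
Let $\Omega$ be pinned and $0<T\le T_0$. The inviscid limit holds on $[0,T]$ if and only if $\ub=0$ on $[0,T]\times\partial\Omega$. Moreover, for every $c<1$ there are $T_1>0$ and an admissible family on $[0,T_1]$, whose total dissipation tends to zero, such that
\[
\lim_{\nu\to0}\|u^\nu(t)-\ub(t)\|^2\ge ct\int_{\partial\Omega}|u_0|^3,\qquad0\le t\le T_1 .
\]
\end{theorem}

The families we construct are defined for all small $\nu$ and consist of smooth solutions. The last assertion shows that Kato's criterion itself is false in pinned domains.

\section{Shear flows on the torus}
In this section $(X,z)\in\TT^2\times\TT$, and paths are required to have constant mean. A \emph{shear flow} is a horizontal field $U\in L^2(\TT_z;\RR^2)$. Its \emph{law} is the distribution of its values. For shear flows with the same mean, we write $U\to U'$ if there are paths with that mean, of arbitrarily small cost and of any duration, which start arbitrarily close to $U$ and end arbitrarily close to $U'$ in $L^2$. This relation is transitive, and closed among flows of a given mean.

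\begin{lemma}\label{L:torus}
If $U$ and $U'$ have mean zero and $\|U\|=\|U'\|$, then $U\to U'$.
\end{lemma}

\begin{proof}
\emph{Step 1: flows with the same law.} By approximation, it suffices to exchange two adjacent steps of a step function whose steps have equal length and whose values have rational differences. Let the two values be $c$ and $c+n$, and choose $k\in\ZZ^2\setminus\{0\}$ orthogonal to $n$. After a slight smoothing, $U=c+\theta_0(z)n$ on an interval $I$ which fills most of the two steps.

Set $\xi=k\cdot(X-ct)/|k|$. By (R), there is a divergence-free field $B(t,\xi,z)$ in the plane of $k$ and $e_3$, supported in $z\in I$, whose time-one flow nearly exchanges the two halves of $I$. Let $\theta$ be transported, in the variables $(\xi,z)$, by $b=\delta B(\delta t,\cdot)$. The field $U+(\theta-\theta_0)n+b$ solves the Euler equations with a force $O(\delta^2)$. Its cost on $[0,1/\delta]$ is $O(\delta)$.

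\emph{Step 2: turning a linear segment.} Suppose that $U=c+(z-z_0)b$ and $U'=c+(z-z_0)b'$ on $I=(z_0-l,z_0+l)$, that $U=U'$ elsewhere, and that $|b|=|b'|=p_0>0$. We claim that $U\to U'$. By Galilean invariance and approximation, we may assume that $c=0$, $z_0=0$, and that $b,b'$ are positive multiples of primitive vectors $k,k'\in\ZZ^2$.

Replace the part of $U$ outside $I$ by a smooth approximation $U_{\rm out}$ which vanishes on $I$. It will not interact with anything below. Choose $a\in C_c^\infty(I)$ with $a^2$ close to $l^2-z^2$ in $H^1(I)$, and an even cutoff $\chi\in C_c^\infty(I)$ equal to $1$ near the support of $a$. Then $\|z\chi+aa'\|$ is small.

Let $n=k/|k|$, $\xi=n\cdot X$, and $\lambda=N|k|$, where $N$ is a large integer. For small $\delta>0$, let $K(t)$ decrease from $1/\delta$ to $0$ according to
\[
\dot K=-\beta,\qquad\beta=\Big(\delta^2+\frac{p_0^2K^2}{1+K^2}\Big)^{1/2},\qquad\text{and set}\quad p=\frac{p_0}{1+K^2}.
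\]
This takes a finite time, and $\dot\beta=-p^2K$. Consider
\[
W=U_{\rm out}+(\beta z\chi-\partial_z\psi)n+\partial_\xi\psi\,e_3,\qquad\psi=\lambda^{-1}pa\sin\vartheta,\qquad\vartheta=\lambda(\xi+Kz).
\]
Up to a gradient, the horizontal average of $\partial_tW+W\cdot\nabla W$ is
\[
(\dot\beta z\chi-p^2Kaa')n=\dot\beta(z\chi+aa')n .
\]
It costs at most $p_0\|z\chi+aa'\|$. For the oscillating part, write
\[
\Delta\psi=-\lambda p_0a\sin\vartheta+\omega_1,\qquad\omega_1=2Kpa'\cos\vartheta+\lambda^{-1}pa''\sin\vartheta .
\]
The first term is annihilated by $\partial_t+\beta z\partial_\xi$, and at each time it is a constant multiple of $\psi$. Both $(\partial_t+\beta z\partial_\xi)\omega_1$ and the Jacobian of $\psi$ and $\omega_1$ are bounded as $N\to\infty$. Thus the oscillating part of the force has bounded curl. It contains only the frequencies $\pm\lambda,\pm2\lambda$ in $\xi$, so its projection is $O(1/\lambda)$. We have therefore joined $U$ to $U_{\rm out}+p_0a\cos(Nk\cdot X)e_3$ at small cost.

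The symmetry $W(t)\mapsto-W(-t)$ preserves cost. Applying it to the same construction for $-U'$, with $-\psi$ in place of $\psi$, we join $U_{\rm out}+p_0a\cos(Nk'\cdot X)e_3$ to $U'$.

To link the two intermediate states, use (R) to find a field $B$ on $\TT^2$ which transports $\theta(0,Y)=\cos(k\cdot Y)$ to a function $\theta(1,Y)$ close to $\cos(k'\cdot Y)$. With $\theta$ and $B$ evaluated at $(t/\tau,NX)$, let
\[
W=U_{\rm out}+p_0a\theta e_3+N^{-1}\big(\tau^{-1}\chi B-p_0a'\nabla_Y\Delta_Y^{-1}\theta\big),\qquad0\le t\le\tau .
\]
This field is divergence-free. Its vertical force is $p_0^2aa'(\theta^2-\nabla_Y\Delta_Y^{-1}\theta\cdot\nabla_Y\theta)$, and its horizontal force is $O_\tau(1/N)$. Taking $\tau$ small and then $N$ large proves the claim.

\emph{Step 3: general laws.} By Step~1, the relation $\to$ depends only on the laws, and it is closed in the quadratic Wasserstein distance. Let $\mu_b$ be the uniform probability measure on the segment $[-b,b]$. Iterating Step~2 and passing to the limit gives
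\begin{equation}\label{move}
\mu+g*\mu_b\to\mu+g*\mu_{b'}\qquad\text{if }\mu\ge0,\ g\ge0,\ |b|=|b'| ,
\end{equation}
whenever the two sides are probability measures with finite second moment.

We may assume $U\ne0$. After truncating, smoothing, centering, and dilating, the two laws are densities $f_0,f_1\in C_c^\infty(\RR^2)$ with mean zero and equal second moments. Let $Q$ be an open square containing their supports. We mix both with a small multiple of one wide even density. Then both are bounded below near $\overline Q$, and $f=f_1-f_0$ is still supported in $Q$.

The function $f(y)$ is orthogonal to $1$ and $y$. Hence $f=\partial_i\partial_jS_{ij}$ with $S\in C_c^\infty(Q)$. Since $f$ is also orthogonal to $|y|^2$, we have $\int\operatorname{tr}S=0$, so $\operatorname{tr}S$ is the divergence of a field in $C_c^\infty(Q)$. Both $\Delta\partial_1$ and $\Delta\partial_2$ lie in the ideal generated by $\partial_1^2-\partial_2^2$ and $\partial_1\partial_2$. It follows that
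\[
f=(\partial_1^2-\partial_2^2)g_1+\partial_1\partial_2g_2,\qquad g_1,g_2\in C_c^\infty(Q).
\]
With $e_\pm=(e_1\pm e_2)/\sqrt2$, Taylor's formula gives, uniformly,
\[
f^s:=6s^{-2}g_1*(\mu_{se_1}-\mu_{se_2})+3s^{-2}g_2*(\mu_{se_+}-\mu_{se_-})=f+O(s^2).
\]
For small $s$, the densities $f_0+tf^s$, $0\le t\le1$, are bounded below near $\overline Q$. Split $g_1,g_2$ into their positive and negative parts. If $M$ is large, four uses of \eqref{move} add $f^s/M$ to any of these densities. Thus $f_0\to f_0+f^s$, and we let $s\to0$.
\end{proof}

\section{Realization of a mean flow}
The purpose of this section is to prove the following statement.

\begin{proposition}\label{P}
Let $\Omega$ be pinned. Suppose that $v\in C([0,T];H)\cap C^1((0,T];H)$, that $v(0)=u_0$, and that
\begin{equation}\label{sub}
\int_\Omega\big(\partial_tv\cdot\phi-v\otimes v:D\phi\big)\le\|u_0\|^2-\|v\|^2\qquad\text{for all }\phi\in\KK,\ 0<t\le T .
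\end{equation}
Then there are two admissible families of smooth solutions such that, respectively,
\begin{itemize}
\item[(i)] $u^\nu(t)\rightharpoonup v(t)$ and $\|u^\nu(t)\|\to\|u_0\|$ for every $t$, and the dissipation tends to zero;
\item[(ii)] $u^\nu(T)\to v(T)$ in $L^2$, and the dissipation tends to $\frac12(\|u_0\|^2-\|v(T)\|^2)$.
\end{itemize}
\end{proposition}

In the next three lemmas $v$ denotes instead a fixed continuous, piecewise smooth path in a finite-dimensional subspace of $\VV$. A \emph{phase} is a solution of $\partial_t\Phi+v\cdot\nabla\Phi=0$ with $\nabla\Phi\ne0$. A \emph{wave} at time $t_0$ is a sequence
\[
v(t_0,x)+A(x,Nk\cdot x),\qquad N\in\mathbb N,
\]
where $|k|=1$, $A\in C_c^\infty(\Omega\times\TT;\RR^3)$, $\langle A\rangle=0$, and $A\cdot k=0$. Its \emph{density} is $e=\langle|A|^2\rangle$, and its \emph{size} is $\|\sqrt e\|$.

A \emph{connection} between two waves is a sequence of paths $u_N=v+N^{-1}\curl\Psi_N$ with the following properties. The endpoints agree with the waves up to $o(1)$ in $L^2$. The $\Psi_N$ are uniformly bounded and supported in a fixed compact subset of $\Omega$. Finally, $|\Delta u_N|\le CN^2$. The cost of a connection is the upper limit of the costs of the $u_N$.

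A connection is \emph{instantaneous} if it takes a time $O(1/N)$. In that case the phase $k\cdot x$ at the final endpoint is understood to have been transported by $v$ from time $t_0$. Instantaneous connections may be concatenated. They may also be placed at the beginning of one of the slow steps of Lemma~\ref{L:step}, overwriting a time $O(1/N)$, because the profile of such a step changes by only $O(1/N)$ in that time.

\begin{lemma}\label{L:switch}
For every $\eps>0$, two waves at time $t_0$ with densities $e,\tilde e$ have an instantaneous connection of cost at most $\|\sqrt e-\sqrt{\tilde e}\|+\eps$.
\end{lemma}

\begin{proof}
Let $\Phi=(\Phi_1,\dots,\Phi_j)$ be phases with independent gradients, and put $\nabla_\Phi=\sum_i\nabla\Phi_i(t_0,x)\partial_{\theta_i}$. Let $\WW(s,x,\theta)$ be smooth on $[0,S]\times\Omega\times\TT^j$ and compactly supported in $x$, with mean zero in $\theta$ and $\nabla_\Phi\cdot\WW=0$. Set $\Psi=-\nabla_\Phi\times\Delta_\Phi^{-1}\WW$ and
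\[
u_N=v+N^{-1}\curl\big[\Psi(N(t-t_0),x,N\Phi(t,x))\big]=v+\WW+O(1/N).
\]
As the phases are transported by $v$,
\[
\partial_tu_N+u_N\cdot\nabla u_N=N(\partial_s\WW+\WW\cdot\nabla_\Phi\WW)+O(1).
\]
By equidistribution of $N\Phi$, the cost is at most
\begin{equation}\label{fast}
\int_0^S\|\partial_s\WW+\WW\cdot\nabla_\Phi\WW+\nabla_\Phi P\|_{L^2(\Omega\times\TT^j)}\,ds
\end{equation}
for any smooth $P$ compactly supported in $x$. We use this bound in two ways.

\emph{(a) Changing the profile.} Suppose that the waves $A,\tilde A$ have the same $k$. Rotate so that $k=e_3$, and take $\Phi(t_0,x)=x$. Partition $\Omega$, up to a null set, into $M$ small open cells $Q_i\ni x_i$. Let $U_i=A(x_i,\cdot)$, and let $\tilde U_i$ be a smooth mean-zero shear flow of norm $\|U_i\|$ nearest to $\tilde A(x_i,\cdot)$. Lemma~\ref{L:torus} gives smooth paths $W_i$ from $U_i$ to $\tilde U_i$ of cost at most $\eps/M$. Shear flows are steady, so these paths may be given a common duration.

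Only now choose cutoffs $\chi_i\in C_c^\infty(Q_i)$ close to $1_{Q_i}$, and let $\WW=\sum\chi_iW_i$. Then \eqref{fast} is at most $|\Omega|^{1/2}\eps+C\sum\|\chi_i^2-\chi_i\|$, with $C$ independent of the cutoffs. The jumps at the two ends cost $\|\sqrt e-\sqrt{\tilde e}\|$ plus an arbitrarily small amount.

\emph{(b) Changing the phase.} Let $\Phi_1,\Phi_2$ be any two phases with independent gradients, and let $n(x)$ be a unit field orthogonal to both gradients at time $t_0$. For a scalar profile $F$, we connect $F(x,N\Phi_1)n$ to $F(x,N\Phi_2)n$ at arbitrarily small cost. By (R), some field $B$ on $\TT^2$ transports $\Theta(0,\theta)=\theta_1$ to a map $\Theta(1,\theta)$ close to $\theta_2$ in $L^2$. Choose fields $\xi_i(x)$ with $\xi_i\cdot\nabla\Phi_j=\delta_{ij}$, and a cutoff $\chi(x)$ equal to $1$ on the support of $F$. For
\[
\WW=F(x,\Theta(s/S,\theta))\,n+S^{-1}\chi\sum_{i=1}^2B_i(s/S,\theta)\,\xi_i
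\]
and $P=0$, the expression \eqref{fast} is $O(1/S)$.

If the two waves have nonparallel wave vectors, we use (a) to pass to a profile polarized along their cross product, then (b), and then (a) again.
\end{proof}

\begin{lemma}\label{L:step}
Let $n$ be a constant unit vector and $F\in C_c^\infty(\Omega\times\TT)$, with $\langle F\rangle=0$. Put $e=\langle F^2\rangle$ and $q=\langle F^3\rangle$. For small $\tau$, any wave of density $e$ at time $t_0$ can be connected to a wave at time $t_0+\tau$ with cost at most
\[
\int_{t_0}^{t_0+\tau}\|\PP(\partial_tv+\div(v\otimes v+e\,n\otimes n))\|\,dt+C\tau^2 .
\]
The final density $\hat e$ is supported in the support of $e$, obeys $|\sqrt{\hat e}-\sqrt e|\le C\tau$, and satisfies
\begin{equation}\label{dens}
\hat e=e-\tau\big(v\cdot\nabla e+2e\,n\cdot Dv\,n+n\cdot\nabla q\big)\big|_{t=t_0}+O(\tau^2).
\end{equation}
The constants depend only on $\Omega$ and on finitely many spatial derivatives of $F$, $v$, and $\partial_tv$.
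\end{lemma}

\begin{proof}
Write $n=k'\times k$ with $k',k$ orthonormal. Let $\Phi$ be the phase which equals $k\cdot x$ at the \emph{final} time $t_0+\tau$. Set $\tilde n=k'\times\nabla\Phi/|k'\times\nabla\Phi|$ and $A=F\tilde n$. Then $\tilde n=n+O(\tau)$, together with its spatial derivatives. By Lemma~\ref{L:switch} we may pass to the wave $A(t_0,x,Nk'\cdot x)$. By part (b) of its proof we may then replace the phase by $\Phi$. Both operations together can be made to cost less than $\tau^2$.

For any mean-zero profile $A(t,x,\theta)$ orthogonal to $\nabla\Phi$, let $\Psi=\partial_\theta^{-1}A\times\nabla\Phi/|\nabla\Phi|^2$ and
\begin{equation}\label{slow}
u_N=v+N^{-1}\curl[\Psi(t,x,N\Phi)]=v+A+N^{-1}\curl_x\Psi .
\end{equation}
The function $B=\nabla\Phi\cdot\curl_x\Psi$ satisfies $\div_xA+\partial_\theta B=0$, and
\begin{gather*}
\partial_tu_N+u_N\cdot\nabla u_N=\partial_tv+v\cdot\nabla v+\FF(A)+O(1/N),\\
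\FF(A)=\partial_tA+(v+A)\cdot\nabla_xA+B\partial_\theta A+A\cdot\nabla v .
\end{gather*}
Integration by parts in $\theta$ gives $\langle\FF(A)\rangle=\div\langle A\otimes A\rangle$. A mean-zero term parallel to $\nabla\Phi$ is a gradient up to $O(1/N)$.

Now take $A=F\tilde n$, and let $G$ be the part of $\FF(A)-\langle\FF(A)\rangle$ orthogonal to $\nabla\Phi$. We apply \eqref{slow} to $\hat A=A-(t-t_0)G$. Since $\FF(\hat A)=\FF(A)-G+O(\tau)$, the cost is as stated. The assertions on $\hat e$ follow from the formula for $\hat A$ and from
\[
2\langle A\cdot G\rangle=2\langle A\cdot\FF(A)\rangle=v\cdot\nabla e+2e\,\tilde n\cdot Dv\,\tilde n+\div(q\tilde n).\qedhere
\]
\end{proof}

The third moment $q$ is not bounded in terms of $e$. This allows us to move energy quickly.

\begin{lemma}\label{L:move}
Let two wave densities have sizes $r_0,r_1$, and let $\eps>0$. For all small $\delta$, a wave with the first density at time $t_0$ can be connected to a wave with the second at time $t_0+\delta$, at cost at most $|r_0-r_1|+\eps$.
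\end{lemma}

\begin{proof}
By Lemma~\ref{L:switch} and approximation, we may assume that the densities have equal integrals and have the form $e_i=\zeta^2g_i$. Here $g_0,g_1$ are smooth and positive, $\zeta\in C_c^\infty(\Omega)$ is nonnegative, $\{\zeta>0\}$ is a smooth domain, and $g_0-g_1$ is supported in a connected open set $O$ on which $\zeta=1$. Then $e_0-e_1=\div Q$ for some $Q\in C_c^\infty(O)$.

Divide the time interval into $3J$ equal stages, and let $j$ cycle through $1,2,3$. In a stage with index $j$, let
\[
\partial_te=-\partial_jq,\qquad q=3Q_j/\delta .
\]
This takes $e_0$ to $e_1$. For a large $J$, independent of $\delta$, we have $e=\zeta^2g$ with $g$ bounded below.

Choose smooth mean-zero functions $F_\pm(\theta)$ with disjoint supports, such that $\langle F_\pm^2\rangle=1$ and $\langle F_\pm^3\rangle=\pm M$. The profile $F=\zeta\sqrt g\,(F_+\cos\varphi+F_-\sin\varphi)$ has $\langle F^2\rangle=e$ and $\langle F^3\rangle=Me^{3/2}(\cos^3\varphi-\sin^3\varphi)$. For large $M$, a smooth choice of $\varphi(t,x)$ near $\pi/4$ gives $\langle F^3\rangle=q$.

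We apply Lemma~\ref{L:step} in the $j$-th coordinate direction, in steps of length $\tau$. After each step we restore the density $e(t)$ by Lemma~\ref{L:switch}. The quotient $|\sqrt{\hat e}-\sqrt{e(t+\tau)}|/\tau$ is bounded as $\tau\to0$ and vanishes off the support of $\zeta$. By \eqref{dens}, it converges locally uniformly in $\{\zeta>0\}$ to $|v\cdot\nabla\sqrt e+\sqrt e\,\partial_jv_j|$, which is bounded independently of $\delta$. The integrand in the cost in Lemma~\ref{L:step} is also bounded independently of $\delta$. Hence the total cost is $O(\delta)$ once $\tau$ is small.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P}]
Fix $\eps>0$ and $u_*\in\VV$ with $\|u_*-u_0\|\le\eps$. On a short interval $[0,t_*]$ we take $u_N=u_*$. By \eqref{pin}, $\KK$ is bounded in $L^2$. We can therefore approximate $v$ in $C^1([t_*,T];H)$, to within $\eps$, by a smooth path $v_1$ in a finite-dimensional subspace of $\VV$, in such a way that
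\[
r_1^2:=\|u_0\|^2+\eps^2-\|v_1\|^2\ge\eps^2/2,\qquad\int G\cdot\phi\le r_1^2\quad\text{for }\phi\in\KK ,
\]
where $G=\PP(\partial_tv_1+v_1\cdot\nabla v_1)$.

We claim that $-G/r_1^2$ lies in the closed convex hull of the fields $\PP\div(a^2n\otimes n)$, where $a\in C_c^\infty(\Omega)$, $\|a\|=1$, and $n$ is a constant unit vector. Otherwise the Hahn-Banach theorem gives $\phi\in H$ and $L$ with
\[
r_1^{-2}\int G\cdot\phi>L>\sup_{a,n}\int a^2\,n\cdot D\phi\,n .
\]
Taking for $a^2$ the translates of a mollifier, we get $D\phi\le L'I$ for some $L'<L$. Taking the trace shows that $L>0$. Then $\phi/L\in\KK$, which is a contradiction.

Let $\gamma>0$. By compactness in time, there are finitely many pairs $(a_i,n_i)$, fields $g_i\in\VV$, and smooth convex weights $c_i(t)$ such that
\[
\|g_i-\PP\div(a_i^2n_i\otimes n_i)\|\le\gamma,\qquad\Big\|G+r_1^2\sum c_ig_i\Big\|\le\gamma .
\]
Let $i(t)$ be a piecewise constant index which cycles rapidly, taking the value $i$ for a proportion $c_i$ of the time. Then
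\[
v_2=v_1+\int_{t_*}^tr_1^2\Big(\sum c_ig_i-g_{i(t')}\Big)dt'
\]
is as close to $v_1$ as we wish, uniformly in time, within a fixed finite-dimensional space. Define $r_2$ from $v_2$ as $r_1$ was defined from $v_1$. We obtain $r_2\ge\eps/2$ and, with $i=i(t)$,
\[
\|\PP(\partial_tv_2+\div(v_2\otimes v_2+r_2^2a_i^2n_i\otimes n_i))\|\les\gamma .
\]

We apply the preceding lemmas with the mean flow $v_2$. At time $t_*$ we jump to a wave of density $r_2^2a_i^2$. If $t_*$ is small, the cost so far is $O(\eps)$. We then take steps as in Lemma~\ref{L:step}, with $F=\sqrt2\,r_2a_i\cos\theta$ and $n=n_i$, where $i(t)$ is constant during each step. A step of small length $\tau$ costs $O(\gamma\tau)$.

For a wave of size $r$, the squared norm of $u_N$ tends to $\|v_2\|^2+r^2$. The norm changes by at most the cost, so the size at the end of a step differs from $r_2$ by $O(\gamma\tau/\eps)$. Lemma~\ref{L:move} then produces the density needed for the next step, at cost $O(\gamma\tau/\eps)$ and in a negligible time. Choosing $\gamma=\eps^2$, we obtain paths $u_N$ on $[0,T]$ of limiting cost $O(\eps)$.

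For (i), take $N=\lfloor\nu^{-1/4}\rfloor$, smooth $u_N$ in time, and call the result $u^\nu$. It is compactly supported in $\Omega$ and solves \eqref{NS} with
\[
f^\nu=\PP(\partial_tu^\nu+u^\nu\cdot\nabla u^\nu-\nu\Delta u^\nu),\qquad\limsup_{\nu\to0}\|f^\nu\|_{L^1L^2}\les\eps .
\]
Now let $\eps\to0$ slowly as $\nu\to0$. The family is admissible and converges weakly to $v$ at every time. Its dissipation tends to zero because $\nu N^2\to0$. The energy equality then gives $\|u^\nu(t)\|\to\|u_0\|$.

For (ii), take $N=\lfloor(\kappa/\nu)^{1/2}\rfloor$, with $\kappa$ so small that $\nu\Delta u_N$ contributes at most $\eps$ to the force. We change the last step, which begins at time $T-\tau$. Using Lemma~\ref{L:switch} and part (b) of its proof, we replace it by \eqref{slow} with
\[
A=\sqrt2\,r_2(T-\tau)\,a_i\exp\Big(-\kappa M^2\int_{T-\tau}^t|\nabla\Phi|^2dt'\Big)\cos(M\theta)\,\tilde n .
\]
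The instantaneous connections last a time $O(1/N)$, so their viscous terms are negligible. The expression $\FF(A)-\kappa|\nabla\Phi|^2\partial_\theta^2A$ is bounded uniformly in $M,\kappa,\tau$. Hence this step adds $O(\tau)$ to the force. For large $M$ we have $|A(T)|\le\eps$. The diagonal argument and the energy equality give (ii).
\end{proof}

\section{The mean flow near the wall}
We next construct a solution of \eqref{sub}. To leading order, it brings $\ub$ linearly to zero across a layer of width proportional to $t$.

\begin{lemma}\label{L:wall}
Let $\Omega$ be pinned, and let $a>0$ be smooth, with $\int_{\partial\Omega}a^3<J:=\int_{\partial\Omega}a|u_0|^2$. For small $T$ there is a field $v$ as in Proposition~\ref{P} such that
\begin{equation}\label{wall}
\|u_0\|^2-\|v(t)\|^2=\tfrac23Jt+o(t),\qquad2\int_\Omega(\ub-v)\cdot\ub=Jt+o(t).
\end{equation}
\end{lemma}

\begin{proof}
Put $s=d/(at)$ and $m=-(1-s)_+\ub$, and write $\PP m=m-\nabla\pi$. The field $m$ is tangent to the boundary, and $|\div m|\les t^{\alpha-1}$ by \eqref{ubar}. If $\pi$ has mean zero, the trace inequality gives
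\[
\|\nabla\pi\|^2=-\int\pi\div m\les t^{\alpha-1}\int_{s<1}|\pi|\les t^\alpha\|\nabla\pi\| .
\]
Thus $\|\nabla\pi\|\les t^\alpha=o(\sqrt t)$. Set
\[
m_1=\int_0^t\bar\omega\times\nabla\pi\,dt',\qquad v=\ub+\PP(m+m_1).
\]
For small $t$, the function $\pi$ is harmonic near the support of $\bar\omega$, so $\|m_1\|_{C^1}\les t^{1+\alpha}$. Hence $\|v\|^2=\|\ub+m\|^2-\|\nabla\pi\|^2+o(t)$, and \eqref{wall} follows from \eqref{layer}.

Let $\phi\in\KK$. In view of \eqref{pin}, integration by parts produces no boundary terms, and the left side of \eqref{sub} equals $\int(\partial_tv+\curl v\times v)\cdot\phi$. Modulo gradients,
\begin{align*}
\partial_tv+\curl v\times v={}&\partial_tm+\curl m\times(\ub+m)\\
&+\curl m\times(\PP m_1-\nabla\pi)+\bar\omega\times\PP m_1+\curl m_1\times v .
\end{align*}
Since $|\curl m|\,|\phi|\les1_{s<1}$, the second line contributes $O(t^{1/2+\alpha})=o(t)$.

For the first line, introduce the nonnegative tensor
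\[
\sigma=\tfrac12(1-s^2)_+\,(\ub-a\nabla d)\otimes(\ub-a\nabla d).
\]
By \eqref{ubar}, the following identities hold in $\{s<1\}$ up to errors $O(d^{\alpha-1})$:
\[
\partial_tm=-\frac st\ub,\qquad\div\sigma=\frac st\ub+\tfrac12\nabla\big(a^2(1-s^2)\big),\qquad\curl m\times(\ub+m)=\tfrac12\nabla\big(|\ub|^2(1-s^2)\big).
\]
By \eqref{pin}, the errors contribute $O(t^{1+\alpha})$. The gradients contribute nothing, as their potentials vanish at $s=1$. Therefore, uniformly in $\phi\in\KK$, the left side of \eqref{sub} is
\[
\int\sigma:D\phi+o(t)\le\int\operatorname{tr}\sigma+o(t)=\frac t3\Big(J+\int_{\partial\Omega}a^3\Big)+o(t).
\]
By \eqref{wall} and the assumption on $a$, this is less than $\|u_0\|^2-\|v\|^2$ for small $t$.
\end{proof}

\section{Inviscid limit}
\subsection{Generic domains are pinned}
\begin{proof}[Proof of Theorem~\ref{T1}]
Let $U$ run over a countable base of nonempty open subsets of $\partial\Omega_0$, and let $M\in\mathbb N$. Denote by $E_{U,M}$ the set of $h\in\mathcal B$ for which some $\phi\in H(\Omega_h)$ has $|\phi|,|D\phi|\le M$ in $\Omega_h$ and $|\phi|\ge1$ on the graph over $U$. If $\Omega_h$ is not pinned, then $h$ belongs to one of these sets. They are closed by (K) and the Arzel\`a-Ascoli theorem. By Baire's theorem, it suffices to show that they have empty interior.

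Take a smooth $h$ and a point of its graph over $U$. In Cartesian coordinates centered at that point, the boundary is $x_3=g_0(x')$, with $\nabla g_0(0)=0$. Replace $g_0$ by $g=g_0+\eps\chi|x'|^{2-\gamma}$, where $0<\gamma<2/p$ and $\chi$ is a cutoff equal to $1$ near $0$. This changes $h$ arbitrarily little in $W^{2,p}$. We show that, in the new domain, every $\phi\in H$ of bounded strain vanishes at the origin.

Fix a horizontal unit vector $e$. For small $s$ and $j=0,1,2$, let $X_j$ be the boundary point above $jse$, and let $n_j=(\nabla g(jse),-1)$. Then
\[
X_j=jse+O(s^{1+\alpha}),\qquad n_j=-e_3+O(s^\alpha).
\]
By (K), rescaled to a boundary box of size comparable to $s$, we have $\phi(x)=\phi(0)+\varpi\times x+O(s)$ in that box. Since $\phi\in C^{1-\alpha}$, also $|\varpi|\les s^{-\alpha}$. The condition $\phi(X_j)\cdot n_j=0$ thus reads
\[
\phi(0)\cdot n_j-js\,(\varpi\times e)\cdot e_3=O(s).
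\]
The second difference in $j$ eliminates $\varpi$ and leaves
\[
\eps(2-\gamma)(2^{1-\gamma}-2)\,s^{1-\gamma}\,\phi(0)\cdot e=O(s).
\]
Letting $s\to0$ gives $\phi(0)\cdot e=0$. As $\phi(0)$ is horizontal, it vanishes.
\end{proof}

\subsection{The dissipation rate}
\begin{proof}[Proof of Theorem~\ref{T2}]
Suppose that $\Omega$ is pinned and that $u_0\not\equiv0$ on $\partial\Omega$. Apply Lemma~\ref{L:wall} with $a$ uniformly close to $(1-\eps)|u_0|$ on the boundary. Proposition~\ref{P}(ii) yields $\mathcal M(T)\ge\frac13JT+o(T)$, with $J$ arbitrarily close to $\int_{\partial\Omega}|u_0|^3$. This is the lower bound.

We prove the upper bound in a general domain. Fix $\eps>0$ and a smooth $a>0$ with $a>|u_0|$ on $\partial\Omega$. Fix also $\rho\in C_c^\infty([0,\infty))$ with $\rho(0)=1$ and $|\rho'|\le1$. Below, $o(\cdot)$ refers to $T\to0$ and is uniform for $0\le t\le T$. Set
\[
\ell(t)=t+\eps T,\qquad\rho_t=\rho\Big(\frac d{a\ell(t)}\Big),\qquad m=-\rho_t\ub,\qquad\zeta=1-\rho_T+\int_t^T\frac{1-\rho_{t'}}{\ell(t')}\,dt' .
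\]
The function $\zeta$ is bounded, depends only on $t$ and $d/a$, and vanishes on $\partial\Omega$. It is independent of $x$ outside a layer $\Gamma=\{d<CT\}$. Its derivative with respect to $d/a$ is at most $1/\ell(T)+\int_t^T\ell^{-2}=1/\ell(t)$ in absolute value.

By \eqref{ubar}, the function $k=-\div(\zeta\ub)=-\ub\cdot\nabla\zeta$ is supported in $\Gamma$ and satisfies
\[
|k|+T|\partial_tk|\les T^{\alpha-1},\qquad\|k\|_{C^{\alpha/2}}\les T^{\alpha/2-1}.
\]
Let $b$ be given by (S). Using $W^{1,6/5}\subset L^2$ and $\alpha>2/3$, we get
\[
\|\nabla b\|_{L^\infty}=o(T^{-1}),\qquad\|\nabla b\|\les1,\qquad\|b\|+T\|\partial_tb\|\les T^{\alpha-1/6}=o(\sqrt T).
\]
The field $Z=\zeta\ub+b$ is Lipschitz, divergence-free, and zero on $\partial\Omega$. We claim that, for some $\delta>0$ and all small $T$,
\begin{equation}\label{Z}
DZ\ge-\frac{1-\delta}{2\ell}I,\qquad\int m\cdot DZ\,m=o(1),\qquad\Big\|\PP\Big(\partial_tZ+2DZ(\ub+m)+\frac{\ub+m}\ell\Big)\Big\|=o(T^{-1/2}).
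\end{equation}

Indeed, $\zeta|\nabla\ub|\les T^{\alpha-1}$, so $DZ$ is the symmetric part of $\ub\otimes\nabla\zeta$ up to $o(1/T)$. The least eigenvalue of this symmetric part is $\frac12(\ub\cdot\nabla\zeta-|\ub||\nabla\zeta|)$. Since $|\ub|/a$ stays below $1$ in $\Gamma$, and $\ub\cdot\nabla\zeta=o(1/T)$, the first two claims follow.

For the third, note that $\ub\,\partial_t\zeta=-(\ub+m)/\ell$, and that $\partial_t\ub+2D\ub\,\ub$ is a gradient. Up to gradients, errors $O(d^{\alpha-1})1_\Gamma$, and the terms containing $b$, only $|\ub|^2(1-\rho_t)\nabla\zeta$ remains. We have $(1-\rho_t)\nabla\zeta=\nabla\eta$ for a bounded function $\eta$ of $t$ and $d/a$ which vanishes outside $\Gamma$. So this term too is a gradient up to $O(d^{\alpha-1})1_\Gamma$, and \eqref{Z} is proved.

Now let $u^\nu$ be admissible, and let $w=u^\nu-\ub$. We omit terms which tend to zero with $\nu$ for fixed $T$. By the energy inequality,
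\[
\mathcal D(t):=\tfrac12\|u_0\|^2-\tfrac12\|u^\nu(t)\|^2=-\int w\cdot\ub-\tfrac12\|w\|^2\ge\nu\int_0^t\|\nabla u^\nu\|^2\ge0 .
\]
Test the Navier-Stokes and Euler equations with $Z$. The viscous term is $O(\sqrt\nu)$ after integration in time. We obtain
\[
\frac d{dt}\int w\cdot Z=\int w\cdot\big(\partial_tZ+2DZ(\ub+m)\big)+\int(w-m)\cdot DZ(w-m)-\int m\cdot DZ\,m .
\]
We insert \eqref{Z}. The error $o(T^{-1/2})\|w\|$ is at most $\frac\delta{2\ell}\|w-m\|^2+o(1)$, because $\|m\|\les\sqrt T$. Hence
\[
\frac d{dt}\int w\cdot Z\ge-\frac1\ell\int w\cdot(\ub+m)-\frac1{2\ell}\|w-m\|^2-o(1)=\frac{\mathcal D}\ell-\frac{\|m\|^2}{2\ell}-o(1).
\]
At time $T$ we have $Z=\ub+m+b$, so that
\[
\int w\cdot Z=-\mathcal D-\tfrac12\|w\|^2+\int w\cdot(m+b)\le-\mathcal D+\tfrac12\|m+b\|^2 .
\]
By \eqref{layer}, $\|m\|^2=\ell\,(\Lambda+o(1))$, where $\Lambda=\int_0^\infty\rho^2\int_{\partial\Omega}a|u_0|^2$. Integrating in time gives
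\[
\mathcal M(T)\le(1+\eps/2)\Lambda T+o(T).
\]
Finally, let $\eps\to0$, $a\to|u_0|$, and $\rho\to(1-s)_+$. Then $\Lambda\to\frac13\int_{\partial\Omega}|u_0|^3$.
\end{proof}

\subsection{Failure of convergence}
\begin{proof}[Proof of Theorem~\ref{T3}]
Suppose first that $u_0\not\equiv0$ on $\partial\Omega$. Choose $a$ as in the lower bound above, and apply Proposition~\ref{P}(i) to the field $v$ of Lemma~\ref{L:wall}. Then
\[
\lim_{\nu\to0}\|u^\nu(t)-\ub(t)\|^2=2\int_\Omega(\ub-v)\cdot\ub=Jt+o(t),
\]
which gives the quantitative assertion. If $u_0$ vanishes on $\partial\Omega$, that assertion follows from Proposition~\ref{P}(i) with $v=\ub$.

Suppose next that $\ub$ does not vanish identically on $[0,T]\times\partial\Omega$. Then it slips at some time $t_0\in(0,T)$. Proposition~\ref{P}(i) with $v=\ub$ gives an admissible family on $[0,t_0]$ which converges strongly to $\ub(t_0)$ at time $t_0$. We continue it by the family just constructed for the datum $\ub(t_0)$. The jump at $t_0$ tends to zero in $L^2$, so it can be smoothed with a force tending to zero in $L^1L^2$. If necessary, we continue up to time $T$ by unforced Leray-Hopf solutions. The resulting family is admissible and does not converge to $\ub$.

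Conversely, suppose that $\ub=0$ on $[0,T]\times\partial\Omega$. Its extension by zero is free of curl and divergence near $\partial\Omega$, and hence harmonic there. By unique continuation, $\ub$ vanishes in a fixed neighborhood of the boundary. It is then a smooth test function for \eqref{NS}, and the relative energy inequality with Gr\"onwall's lemma shows that every admissible family converges to it.
\end{proof}

\end{document}
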